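\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\D}{\mathscr{D}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\He}{\mathscr{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
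\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\len}{length}

\title{Minimal Idempotents and Cohomology Jump Loci\\ on Semiabelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a semiabelian variety over an algebraically closed field of characteristic $p\geq 0$ and let $\ell\neq p$ be a prime. We prove that the cohomology jump loci of any constructible complex on $G$, with $\ell$-adic or mod $\ell$ coefficients, are finite unions of cosets defined by algebraic subgroups of $G$. The complex need not be of arithmetic origin, and no weights or Hodge theory are used. We also prove generic vanishing and classify the simple perverse sheaves of Euler characteristic zero. In particular, we answer a question of Bhatt, Schnell and Scholze on abelian varieties in characteristic $p$, and we extend the structure theorem for jump loci of smooth complex varieties to coefficients of positive characteristic. The method comes from Deshpande's work on minimal idempotents: we attach a minimal idempotent to a component of the support of a Mellin transform, and we show that it comes from a subgroup equipped with a multiplicative local system.
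\end{abstract}

\tableofcontents

\section{Introduction}
Let $G$ be a semiabelian variety over an algebraically closed field $k$ of characteristic $p\geq 0$, and let $K$ be a constructible complex on $G$. The cohomology groups of the twists of $K$ by multiplicative local systems play the role of a Fourier transform of $K$. The sets of local systems on which their dimensions jump are called the cohomology jump loci of $K$. When $K$ is the direct image of the constant sheaf under the Albanese map of a variety $X$, these loci govern the cohomology of the abelian covers of $X$.

For $k=\C$ and complex coefficients, the basic theorem of the subject says that jump loci are finite unions of translated subtori. It goes back to Green and Lazarsfeld \cite{GrL} and Simpson \cite{Si}, and it was extended to open varieties in \cite{Ar}, \cite{BW}. Arbitrary complexes were treated by Schnell \cite{Sch} on abelian varieties (see also \cite{KW}) and by Liu, Maxim and Wang \cite{LMW2} on semiabelian varieties. In characteristic $p$, Gabber and Loeser \cite{GL} developed the theory for tori. For groups with a nonzero abelian part, generic vanishing and structure theorems are due to Weissauer \cite{We1}, Esnault and Kerz \cite{EK}, Forey, Fres\'an and Kowalski \cite{FFK} and Zurbuchen \cite{Zu}; see also \cite{BaS} for uniform results on tori. Those theorems concern $\overline{\Q}_\ell$-complexes of arithmetic origin, for which weights and the hard Lefschetz theorem are available.

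Two cases are left out. The first is that of general complexes in characteristic $p$. Here Bhatt, Schnell and Scholze \cite{BSS} asked whether the vanishing theorem underlying generic vanishing holds for mod $\ell$ sheaves. The second is that of coefficients of characteristic $\ell$, even when $k=\C$. There generic vanishing is known (\cite{BSS}, \cite{LMW1}), and so is the structure of the loci for the first cohomology of compact K\"ahler manifolds \cite{Del}. To our knowledge, the general structure theorem was open in both cases. In this paper we prove it, by one argument which covers both.

\subsection{Notation and conventions}
We fix a prime $\ell\neq p$, and we let $\Lambda$ be an algebraic closure of either $\Q_\ell$ or $\F_\ell((t))$. The letter $E$ denotes a finite extension of that local field inside $\Lambda$, with valuation ring $\cO$, uniformizer $\varpi$ and finite residue field $\F$. For a variety $X$ over $k$ we put $\D(X,E)=D^b_c(X,\cO)[1/\varpi]$ (see \cite{Ek}) and $\D(X)=\varinjlim_E\D(X,E)$. Complexes with finite coefficients are included by extending scalars from $\F$ to $\F((t))$. Functors between these categories, and tensor products of complexes, are derived.

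The \emph{constituents} of a complex $K$ are the simple subquotients of its perverse cohomology sheaves $\pH^iK$. Every perverse $E$-sheaf has an $\cO$-model whose reduction modulo $\varpi$ is perverse. We write $\eu(K)$ for the Euler characteristic with compact support.

Subgroups of $G$ are closed, reduced and connected. We denote by $\alpha:G\to A$ the quotient by the maximal torus and set
\[
a(G)=\dim A,\qquad r(G)=\dim G+a(G).
\]
Thus the Tate module $T_\ell G$ has rank $r(G)$. We write $K*L$ for convolution with compact support, $\delta$ for its unit, and $K^\vee$ for the pullback of the Verdier dual $\mathbb{D}K$ under inversion. Verdier duality gives $\Hom(K*L,\delta)=\Hom(K,L^\vee)$. Hence $[L,K]:=(L*K^\vee)^\vee$ satisfies
\begin{equation}\label{adj}
\Hom(K'*L,K)=\Hom(K',[L,K]).
\end{equation}

\subsection{Main goal}
Our goal is to show that every component of a jump locus comes from a subgroup of $G$. The model for our approach is \cite{Des}. Following Boyarchenko and Drinfeld \cite{BD}, that paper divides the convolution category of a solvable group into pieces by means of minimal idempotents, and proves that each minimal idempotent comes from a pair formed by a subgroup and a multiplicative local system on it. The key step (\cite[\S7]{Des}) concerns tori. It combines the Mellin transform, the invariance of the Euler characteristic under twisting, and induction over quotient groups.

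In \cite{Des} the known structure of the Mellin transform is used to determine the idempotents. We go in the opposite direction. Given a component $Z$ of the support of a Mellin transform, we localize the convolution category at the generic point of $Z$ and find a minimal idempotent $e$ there. We then count morphisms from $e$ to its twists by unipotent local systems in two ways. Since $e$ is an idempotent, there are at least as many as there are differential operators on $Z$, up to a constant factor. Since $e$ is a simple perverse sheaf, their number is bounded in terms of the subgroup generated by its support. Comparing the two counts shows that $Z$ is a coset.

\section{Definitions and main results}

\subsection{Multiplicative local systems and pairs}
Let $\Pi(G)=\varprojlim_nG(k)[n]$, where $n$ runs over all positive integers. It is the Galois group of the tower of \'etale isogenies onto $G$. Let $\hG$ be the group of continuous characters $\chi:\Pi(G)\to E^\times$, for varying $E$. Each $\chi$ defines a multiplicative rank one local system $\cL_\chi$, and we put $K_\chi=K\otimes\cL_\chi$. The functor $K\mapsto R\Gamma_c(G,K_\chi)$ takes convolution to tensor product. For a subgroup $B$, the group $\Pi(B)$ is a direct summand of $\Pi(G)$ with quotient $\Pi(G/B)$.

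\begin{defn}
A \emph{pair} $(B,\psi)$ consists of a subgroup $B\subset G$ and a character $\psi\in\widehat B$. The associated \emph{linear subset} is
\[
\hG_{B,\psi}=\{\chi\in\hG:\chi|_B=\psi\}.
\]
It is a coset of $\widehat{G/B}$, and it is proper if and only if $B\neq0$. A perverse sheaf $P$ is \emph{degenerate} if $P_\chi\cong q^*Q[\dim B]$ for some $\chi\in\hG$, some quotient $q:G\to G/B$ with $B\neq0$ and some perverse sheaf $Q$ on $G/B$.
\end{defn}

A nontrivial multiplicative local system on $B$ has no cohomology. So if $P$ is degenerate, then $R\Gamma_c(G,P_\chi)=0$ for $\chi$ outside one proper linear subset.

\subsection{Main results}
The jump loci of $K\in\D(G)$ are the sets
\[
V^i_j(K)=\{\chi\in\hG:\dim H^i_c(G,K_\chi)\geq j\}.
\]
In \S\ref{mellin} we set up the Mellin transform and bound its amplitude, using two geometric facts which are proved in the Appendix. In \S\ref{idem} we construct and analyze the minimal idempotents. Using them, in \S\ref{pf12} we will prove

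\begin{thm}\label{main1}
For every $K\in\D(G)$ and all $i,j$, the set $V^i_j(K)$ is a finite union of linear subsets. The same holds with $H^i$ in place of $H^i_c$.
\end{thm}

\begin{thm}\label{main2}
Let $P\in\D(G)$ be perverse.
\begin{itemize}
\item[(i)] For $\chi$ outside a finite union of proper linear subsets, $H^i_c(G,P_\chi)=H^i(G,P_\chi)=0$ for all $i\neq0$.
\item[(ii)] If $\hG_{B,\psi}\subset V^i_1(P)$, then $-a(B)\leq i\leq\dim B$.
\end{itemize}
\end{thm}

Note that $\hG$ contains characters of all orders allowed by $\Lambda$ and $\Pi(G)$, and not only those of $T_\ell G$. The finiteness in these theorems holds on the whole of $\hG$. In \S\ref{pf3} we will prove

\begin{thm}\label{main3}
\begin{itemize}
\item[(i)] If $K\in\D(G)$ is nonzero, then $R\Gamma_c(G,K_\chi)\neq0$ for some $\chi\in\hG$.
\item[(ii)] A simple perverse sheaf $P\in\D(G)$ satisfies $\eu(P)\geq0$, with equality if and only if $P$ is degenerate.
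\end{itemize}
\end{thm}

For tori and $\overline{\Q}_\ell$-coefficients this is due to Laumon and to Gabber and Loeser (\cite[Prop.~3.4.5, Thm.~0.3]{GL}). Finally, in \S\ref{conseq} we deduce two statements on cohomology in characteristic $\ell$. The first answers the question of \cite{BSS}.

\begin{cor}\label{cor1}
Let $\cF$ be a constructible $\F_\ell$-sheaf on an abelian variety $A$ over $k$. Then $\varinjlim_nH^i(A,[\ell^n]^*\cF)=0$ for $i>\dim\operatorname{Supp}\cF$.
\end{cor}

\begin{cor}\label{cor2}
Let $X$ be a smooth connected complex variety and let $\Omega$ be an algebraically closed field of characteristic $\ell$. For all $i,j$, the set of $\rho\in\Hom(\pi_1(X),\Omega^\times)$ with $\dim H^i(X,\cL_\rho)\geq j$ is a finite union of torsion translates of subtori.
\end{cor}

\section{The Mellin transform}\label{mellin}
In this section and the next we fix $E$ and work in $\D(G,E)$.

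\subsection{Definition and formal properties}
Let $R=R(G)=\cO[[T_\ell G]][1/\varpi]$, with augmentation ideal $\fm$. This is a regular Jacobson domain. Its maximal ideals all have height $r(G)$, and they are the kernels of the characters of $T_\ell G$ with values in finite extensions of $E$. The tautological character of $T_\ell G$ defines a rank one local system $\cL_R$, and the Mellin transform is the perfect complex
\[
\M(K)=R\Gamma_c(G,K\otimes\cL_R).
\]
As in \cite[\S3]{GL}, it is constructed by choosing an $\cO$-model, passing to the limit over the finite quotients of $\cO[[T_\ell G]]$ and inverting $\varpi$. We also use $\M$ for complexes over $\cO$ and over $\F$, where the rings are $\cO[[T_\ell G]]$ and $\F[[T_\ell G]]$. It has the following properties.
\begin{itemize}
\item[(M1)] For a homomorphism $f:G\to G'$ we have $\M(f_!K)=\M(K)\otimes_RR(G')$. Twisting by an $E$-valued character $\chi$ of $T_\ell G$ corresponds to base change along $\gamma\mapsto\chi(\gamma)\gamma$. The fibre of $\M(K)$ at a closed point $\chi$ is $R\Gamma_c(G,K_\chi)$.
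\item[(M2)] $\M(K*L)=\M(K)\otimes_R\M(L)$.
\item[(M3)] The cup product pairing gives a map $\M(K^\vee)\to R\Hom_R(\M(K),R)$. Its fibre at $\chi$ is the map $R\Gamma_c(G,(K^\vee)_\chi)\to R\Gamma(G,(K^\vee)_\chi)$ which forgets supports.
\end{itemize}
These follow from the projection formula, the K\"unneth formula and Poincar\'e duality.

Let $N$ be a finite-dimensional $R$-module killed by a power of $\fm$. For an $R$-module $M$ we give $M\otimes_EN$ the diagonal action. The functor $-\otimes_EN$ is exact, and it is left and right adjoint to $-\otimes_EN^*$, where $N^*$ is the contragredient. Let $\cL_N$ be the unipotent local system with fibre $N$ on which $\gamma\in T_\ell G$ acts as $\gamma^{-1}$. The substitution $v\otimes\gamma\mapsto\gamma v\otimes\gamma$ moves the action on $N$ from the monodromy of $\cL_N\otimes\cL_R$ to its module structure. Hence
\begin{itemize}
\item[(M4)] $H^i\M(K\otimes\cL_N)\cong H^i\M(K)\otimes_EN$.
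\end{itemize}

We will also need two standard results.

\begin{prop}[Deligne, see \cite{Il}]\label{deligne}
We have $\eu(K_\chi)=\eu(K)$ for all $\chi\in\hG$.
\end{prop}

Indeed, Deligne's theorem says that the Euler characteristic is unchanged by a rank one twist whose reduction has inertia groups of order prime to $p$ on a compactification. This applies because the $p$-part of $\cL_\chi$ is pulled back from the proper variety $A$.

\begin{lem}[Acyclicity lemma, see \cite{PS}]\label{acyc}
Let $C^u\to\cdots\to C^v$ be a complex of finite free modules over a regular local ring of dimension $m\geq v-u$. If $H^i(C)$ has finite length for all $i<v$, then $H^i(C)=0$ for all $i<v$. If moreover $H^v(C)$ is nonzero and of finite length, then $v-u=m$.
\end{lem}

\subsection{Amplitude on abelian varieties}
For a prime $\eta$ we write $\kappa(\eta)$ for its residue field.

\begin{prop}\label{ampab}
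Let $P$ be a perverse sheaf on an abelian variety $A$, with coefficients in $\F$ or in $E$. If $H^i(\M(P)\otimes\kappa(\eta))\neq0$, then $2|i|\leq\hgt\eta$.
\end{prop}

\begin{proof}
Let $g=\dim A$. First take coefficients in $\F$, and write $S=\F[[T_\ell A]]=\F[[x_1,\dots,x_{2g}]]$, $C=\M(P)$ and $d=\dim S/\eta$. We may assume that $i$ is the largest or the smallest degree in which $C\otimes\kappa(\eta)$ has cohomology.

Let $n$ be a power of $\ell$. Let $S'=\F[[x_1^n,\dots,x_{2g}^n]]$ be the subring of $n$-th powers and put $\eta'=\eta\cap S'$. Since $S$ is finite free over $S'$, we may view $C$ as a perfect complex over $S'$. Its fibre at the closed point is $R\Gamma(A,[n]^*P)$, and its fibre at $\eta'$ is $C\otimes_SS_\eta/\eta'S_\eta$. The latter has nonzero cohomology in degree $i$, because a minimal complex of free modules over an Artinian local ring has cohomology at both ends: use Nakayama's lemma at the top and the socle at the bottom.

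By Cohen's structure theorem, $\kappa(\eta)$ is finite over $\Frac\F[[y_1,\dots,y_d]]$. So it has degree $n^d$ over its subfield $\kappa(\eta')$ of $n$-th powers. Semicontinuity over $S'$ and Proposition \ref{growth} now give
\[
n^d\leq\dim H^i(A,[n]^*P)=O(n^{2g-2|i|}).
\]
Letting $n\to\infty$, we get $d\leq2g-2|i|$.

For coefficients in $E$, choose an $\cO$-model with perverse reduction. The primes of the local ring $\cO[[T_\ell A]]$ at which the fibre of its Mellin transform has nonzero $H^i$ form a closed set. This set meets $\{\varpi=0\}$ in dimension at most $2g-2|i|$. So it has dimension at most $2g+1-2|i|$, that is, codimension at least $2|i|$.
\end{proof}

\subsection{Toric and non-toric primes}

\begin{defn}
A prime $\eta\subset R$ is \emph{toric} if $\eta\cap R(T)\neq0$ for some one-dimensional subtorus $T\subset G$.
\end{defn}

The zero ideal is non-toric, and so is every prime contained in a non-toric prime. Toric primes will be handled by passing to $G/T$. At the other primes $G$ behaves like an abelian variety:

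\begin{prop}\label{amp}
Let $\eta$ be non-toric.
\begin{itemize}
\item[(i)] For every $K$, the map in (M3) is an isomorphism at $\eta$.
\item[(ii)] If $P$ is perverse and $H^i(\M(P)\otimes\kappa(\eta))\neq0$, then $2|i|\leq\hgt\eta$.
\end{itemize}
\end{prop}

\begin{proof}
The elements $\Delta\in R$ provided by Proposition \ref{boundary} do not lie in $\eta$. For (i), take the element attached to $K^\vee$. The cone of the map in (M3) has zero fibre at every closed point of $\Spec R[1/\Delta]$, so it vanishes there.

For (ii), take the element attached to $P$. Choose a closed point $\chi$ of $Z=\Spec R/\eta$ with $\chi(\Delta)\neq0$, and let $E'$ be its residue field. Since $\alpha$ is affine, $\alpha_!P_\chi=\alpha_*P_\chi$ is perverse by Artin's theorem. By (M1), its Mellin transform is the restriction of $\M(P)_{E'}$ to the translate by $\chi$ of $\Spec R(A)_{E'}$. This translate is cut out by $r(G)-r(A)$ equations and meets $Z_{E'}$. By Krull's theorem, the intersection has a component of codimension at most $\hgt\eta$ in it. By semicontinuity, the fibre of $\M(P)$ has nonzero $H^i$ along that component. Now apply Proposition \ref{ampab}.
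\end{proof}

Taking $\eta=0$ we obtain

\begin{cor}\label{generic}
The functor $K\mapsto\M(K)\otimes\Frac R$ is $t$-exact and takes convolution to tensor product. It sends a perverse sheaf $P$ to a vector space of dimension $\eu(P)$.
\end{cor}

We say that a complex of modules has finite length if its total cohomology does.

\begin{lem}\label{exact}
Let $\eta$ be non-toric.
\begin{itemize}
\item[(i)] If $P$ is perverse and $\M(P)_\eta$ is nonzero and of finite length, then $\hgt\eta=2c$ is even and $\M(P)_\eta$ has cohomology only in degree $c$.
\item[(ii)] The complex $\M(K)_\eta$ has finite length (resp.\ is zero) if and only if the same is true for all constituents of $K$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), apply Lemma \ref{acyc} to a minimal free complex representing $\M(P)_\eta$, using Proposition \ref{amp}(ii). It follows that if all constituents of $K$ have Mellin transforms of finite length at $\eta$, then so does $K$, and the total length of $\M(K)_\eta$ is the sum of their lengths.

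Suppose that some constituent has a Mellin transform of infinite length at $\eta$. Choose $\xi\subsetneq\eta$ minimal in the union of the supports of the transforms of the constituents. The previous observation, applied at $\xi$, gives $\M(K)_\xi\neq0$. So $\M(K)_\eta$ has infinite length. This proves the first assertion of (ii), and the additivity of lengths gives the second.
\end{proof}

\section{Minimal idempotents}\label{idem}
Throughout this section, $\eta$ is a non-toric prime which is minimal in the support of $\M(P)$ for some perverse sheaf $P$. By Lemma \ref{exact} we have $\hgt\eta=2c$ for an integer $c$.

\subsection{The Hecke category of a prime}
Let $\I$ (resp.\ $\J$) be the full subcategory of those $K\in\D(G,E)$ for which $\M(K)_\eta$ has finite length (resp.\ is zero). By (M2) and Proposition \ref{amp}(i),
\begin{equation}\label{mhom}
\M([L,K])_\eta\cong R\Hom_{R_\eta}(\M(L)_\eta,\M(K)_\eta).
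\end{equation}
So both $\I$ and $\J$ are stable under $\vee$, and under $*$ and $[\,,\,]$ with arbitrary objects. In particular the adjunction (\ref{adj}) passes to the Verdier quotient $\D(G,E)/\J$. By Lemma \ref{exact}(ii), this quotient has a $t$-structure whose heart is the Serre quotient of the category of perverse sheaves by those lying in $\J$ (see \cite[\S3.6]{GL}). For the rest of this section, morphisms between complexes are taken in the quotient.

\begin{defn}
The \emph{Hecke category} $\He$ of $\eta$ is the Serre subcategory of this heart formed by the perverse sheaves in $\I$. For $Q\in\He$ we put $\omega(Q)=H^c\M(Q)_\eta$.
\end{defn}

The category $\He$ contains $P\neq0$, and its objects have finite length. By Lemma \ref{exact}, $\omega$ is an exact faithful functor to $R_\eta$-modules of finite length, and $\omega(\pH^iK)=H^{i+c}\M(K)_\eta$ for $K\in\I$.

Let $Q,Q'\in\He$. By (M2) and (\ref{mhom}), in the quotient $Q*Q'$ lies in degrees $\leq c$ and $[Q,Q']$ lies in degrees $\geq-c$. In the manner of Lusztig's truncated convolution \cite{Lu}, we define
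\[
Q\odot Q'=\pH^c(Q*Q'),\qquad\iHom(Q,Q')=\pH^{-c}[Q,Q'].
\]
Then
\begin{equation}\label{omega}
\omega(Q\odot Q')\cong\omega(Q)\otimes_{R_\eta}\omega(Q'),\qquad
\omega(\iHom(Q,Q'))\cong\Hom_{R_\eta}(\omega(Q),\omega(Q')),
\end{equation}
with the ordinary tensor product of modules, and (\ref{adj}) gives
\begin{equation}\label{adj2}
\Hom(Q''\odot Q,Q')=\Hom(Q'',\iHom(Q,Q')).
\end{equation}
By (\ref{omega}), the product $\odot$ of two nonzero objects is nonzero.

\subsection{Construction of the idempotent}
If $c>0$, the unit $\delta$ does not belong to $\He$. The next proposition provides a substitute $e$, together with an arrow $\delta\to e[c]$ which plays the role of the closed idempotent arrows of \cite{BD}, \cite{Des}. Related objects were constructed by Weissauer \cite{We2} using the decomposition theorem, which we do not have.

\begin{prop}\label{unit}
The functor $h(Q)=\Hom(\delta,Q[c])$ is left exact on $\He$, and $h(\iHom(Q,Q'))=\Hom(Q,Q')$. There is a simple object $e\in\He$ such that:
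\begin{itemize}
\item[(i)] $\iHom(e,Q)$ is isomorphic to a subobject of $Q$, for every $Q\in\He$;
\item[(ii)] $e\odot Q\cong Q$ for every simple $Q\in\He$, and in particular $e\odot e\cong e$;
\item[(iii)] $0<\dim h(e)<\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Since $\delta$ is perverse, $\Hom(\delta,Q[j])=0$ for $Q\in\He$ and $j<0$. On the other hand, $\Hom(\delta,[P,P])=\End(P)\neq0$, and $[P,P]$ lies in degrees $\geq-c$. So there is a least $j$ for which the functor $h_j(Q)=\Hom(\delta,Q[j])$ is nonzero on $\He$, and $j\leq c$. By minimality, $h_j$ is left exact and
\begin{equation}\label{hj}
h_j(\iHom(Q,Q'))=\Hom(\delta,[Q,Q'][j-c])=\Hom(Q,Q'[j-c]).
\end{equation}
Choose a simple $e$ with $h_j(e)\neq0$. Under (\ref{adj2}), the identity of $e\odot e\neq0$ corresponds to a nonzero map $e\to\iHom(e,e\odot e)$, which is injective because $e$ is simple. Hence (\ref{hj}) is nonzero for $Q=e$ and $Q'=e\odot e$. There are no morphisms of negative degree between objects of a heart, so $j=c$. This proves the assertions about $h$.

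Fix a nonzero $u\in h(e)$. For any $Q$, composition with $u$ defines an injection $\Hom(e,Q)\to h(Q)$, since a nonzero map out of $e$ is a monomorphism and $h$ is left exact. We obtain injections
\[
\Hom(Q,\iHom(e,Q'))=\Hom(e\odot Q,Q')=\Hom(e,\iHom(Q,Q'))\hookrightarrow\Hom(Q,Q'),
\]
natural in $Q$ and $Q'$. By Yoneda's lemma, they come from a monomorphism $\iHom(e,Q')\to Q'$ and from an epimorphism $Q\to e\odot Q$. This gives (i) and (ii). Finally, $\iHom(e,e)$ is a nonzero subobject of $e$, so $h(e)\cong\End(e)$, which is finite-dimensional.
\end{proof}

We call $e$ the \emph{minimal idempotent} of $\eta$. It is unique up to isomorphism by (ii), and we represent it by a simple perverse sheaf on $G$.

\subsection{Analysis of the idempotent}
Put $d=\dim R/\eta=r(G)-\hgt\eta$ and $N_n=(R/\fm^n)^*$. The module in the next lemma may be thought of as the module of differential operators of order less than $n$ on $\Spec R/\eta$.

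\begin{lem}\label{diffop}
The $R/\eta$-module $\Hom_R(R/\eta,R/\eta\otimes_EN_n)$ has rank at least $\binom{n-1+d}{d}$.
\end{lem}

\begin{proof}
By adjunction, this module is the $R/\eta$-dual of $W=(R/\eta\otimes_EN_n^*)/\eta(R/\eta\otimes_EN_n^*)$. Since $R$ is Jacobson, the rank of $W$ is the dimension of its fibre at some closed point $\chi$ of $\Spec R/\eta$. Let $E'$ be the residue field of $\chi$, viewed as an $R$-module, and let $\fm_\chi$ be the kernel of $R_{E'}\to E'$. The dual of the fibre is
\[
\Hom_R(R/\eta\otimes_EN_n^*,E')=\Hom_R(R/\eta,E'\otimes_EN_n).
\]
The module $E'\otimes_EN_n$ is isomorphic to the linear dual of $R_{E'}/\fm_\chi^n$. So the fibre has the same dimension as $(R/\eta)_{E'}/\fm_\chi^n$. The local ring of $(R/\eta)_{E'}$ at $\chi$ has dimension $d$, so its Hilbert--Samuel function is at least $\binom{n-1+d}{d}$.
\end{proof}

\begin{prop}\label{lower}
There is $\epsilon>0$ such that $\dim\Hom(e,e\otimes\cL_{N_n})\geq\epsilon n^d$ for all $n\geq1$.
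\end{prop}

\begin{proof}
Put $N=N_n$ and $Q=e\otimes\cL_N$. This object has length $\dim N$ and all its constituents are $e$. The functors $-\otimes\cL_N$ and $-\otimes\cL_{N^*}$ are adjoint and preserve $\J$, so they remain adjoint on the quotient. Since $\delta\otimes\cL_{N^*}$ is a direct sum of $\dim N$ copies of $\delta$, we get
\[
\dim h(Q)=\len(Q)\cdot\dim h(e).
\]
By Proposition \ref{unit}(i), $Q'=\iHom(e,Q)$ is a subobject of $Q$. Left exactness gives $\dim h(Q/Q')\leq\len(Q/Q')\cdot\dim h(e)$, and therefore
\[
\dim\Hom(e,Q)=\dim h(Q')\geq\dim h(Q)-\dim h(Q/Q')\geq\len(Q').
\]
All constituents of $Q'$ are $e$, so by (\ref{omega})
\[
\len(Q')\cdot\len\omega(e)=\len\Hom_{R_\eta}(\omega(e),\omega(Q))\geq\len\Hom_{R_\eta}(\kappa(\eta),\omega(Q)).
\]
The prime $\eta$ is minimal in the support of $H^c\M(e)$, so this module contains $R/\eta$. By (M4), $\omega(Q)$ contains $(R/\eta\otimes_EN)_\eta$. We conclude by Lemma \ref{diffop}.
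\end{proof}

Let $X$ be the support of $e$, and let $B\subset G$ be the subgroup generated by the differences of points of $X$.

\begin{prop}\label{upper}
We have $\dim\Hom(e,e\otimes\cL_{N_n})=O(n^{r(G)-r(B)})$.
\end{prop}

\begin{proof}
Neither object has a constituent in $\J$, so these are ordinary morphisms of perverse sheaves. Let $U\subset X$ be a smooth dense open set on which $e$ is a shift of a local system $\cF$. As $e$ is simple, restriction to $U$ embeds our space in $\Hom_{\pi_1(U)}(\cF\otimes\cF^*,\cL_{N_n})$.

Let $\Gamma$ be the image of $\pi_1(U)$ in $T_\ell G$. Every simple subrepresentation of $N_n$ is trivial. By induction on the length of $\cF\otimes\cF^*$, the last space therefore has dimension at most $(\operatorname{rank}\cF)^2\dim N_n^\Gamma$. Moreover $N_n^\Gamma$ is dual to $\cO[[T_\ell G/\Gamma]][1/\varpi]/\fm^n$, so its dimension is $O(n^{r(G)-\operatorname{rank}\Gamma})$.

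It remains to see that $\operatorname{rank}\Gamma\geq r(B)$. For large $m$, the alternating sum $U^{2m}\to B$ is a dominant map of smooth varieties. So the image of $\pi_1(U^{2m})$ is open in $T_\ell B$. This image lies in $\Gamma$, because addition on $G$ induces addition on $T_\ell G$.
\end{proof}

For a subgroup $B$ and an $E$-valued character $\psi$ of $T_\ell B$, let $\fp_{B,\psi}\subset R$ be the ideal generated by the elements $\gamma-\psi(\gamma)$ with $\gamma\in T_\ell B$. It is a prime of height $r(B)$.

\begin{thm}\label{pair}
After a finite extension of $E$, some prime above $\eta$ is of the form $\fp_{B,\psi}$.
\end{thm}

\begin{proof}
Comparing Propositions \ref{lower} and \ref{upper}, we get $d\leq r(G)-r(B)$, that is, $\hgt\eta\geq r(B)$. On the other hand, $e$ is a translate of a sheaf on $B$. By (M1) and (M2), the support of $\M(e)$ is the preimage of a closed subset of $\Spec R(B)$. Since $\eta$ is minimal in this support, it is minimal in its fibre over $\eta_B=\eta\cap R(B)$. Hence
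\[
r(B)\leq\hgt\eta\leq\hgt\eta_B\leq r(B).
\]
So $\eta_B$ is maximal, and it defines a character $\psi$ with values in $E'=R(B)/\eta_B\subset\kappa(\eta)$. The kernel of $R_{E'}\to\kappa(\eta)$ lies above $\eta$, has height $r(B)$ and contains $\fp_{B,\psi}$. Thus it equals $\fp_{B,\psi}$.
\end{proof}

\begin{rk}
If $\eta=\fp_{B,\psi}$ is non-toric, then $B$ is an abelian variety of dimension $c$. The natural map from $\delta$ to the complex $\cL_\psi^{-1}[2c]$ on $B$ has Mellin transform $R\to R/\eta$. So $e[c]$ is $\cL_\psi^{-1}$ tensored with the dualizing complex of $B$. This is the formula for the idempotent of a pair in \cite{BD}, \cite{Des}. In our case it is an idempotent only after truncation, because $B$ has higher cohomology.
\end{rk}

\section{Semiabelian varieties}
We now work in $\D(G)$, and we enlarge $E$ whenever necessary.

\subsection{Sheaves of Euler characteristic zero}
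Let $q:G\to G/B$ be a quotient map. It is the composite of an affine map of relative dimension $\dim B-a(B)$ and a proper map of relative dimension $a(B)$. Hence, for $P$ perverse,
\begin{equation}\label{range}
\pH^i(q_!P)=0\quad\text{unless}\quad-a(B)\leq i\leq\dim B.
\end{equation}
This interval has length $r(B)$.

\begin{prop}\label{degenerate}
Assume that Theorem \ref{main1} holds for groups of dimension less than $\dim G$. Let $P\in\D(G)$ be a simple perverse sheaf such that $\eu(P)=0$ and $R\Gamma_c(G,P_\chi)\neq0$ for some $\chi$. Then $P$ is degenerate.
\end{prop}

\begin{proof}
By Proposition \ref{deligne} we are free to twist $P$, so we may assume that $\M(P)\neq0$. Let $\eta$ be a minimal prime in its support. By Corollary \ref{generic}, $\eta\neq0$.

We claim that, after enlarging $E$, we may take $\eta=\fp_{B,\psi}$. If $\eta$ is non-toric, this is Theorem \ref{pair}. If $\eta$ is toric, then $\eta\cap R(T)$ is a maximal ideal for some one-dimensional subtorus $T$. After enlarging $E$ and twisting, it is the augmentation ideal. By (M1), $\eta$ is then a minimal point in the support of the Mellin transform of the direct image with compact support of $P$ on $G/T$. By Theorem \ref{main1} for $G/T$, the closed points of this support are cut out by a finite union of linear subsets. This proves the claim.

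Since $\eta\neq0$, we have $B\neq0$. Twisting once more, we may assume that $\psi=1$. Let $q:G\to G/B$ and $b=\dim B$. By (M1) and Corollary \ref{generic},
\[
H^i(\M(P)\otimes\kappa(\eta))=\M(\pH^iq_!P)\otimes\Frac R(G/B).
\]
By (\ref{range}), $\M(P)_\eta$ is represented by a free complex in degrees $[-a(B),b]$. It is nonzero and of finite length, and $\dim R_\eta=a(B)+b$. So Lemma \ref{acyc} shows that its cohomology lies in degree $b$. Therefore $Q=\pH^b(q_!P)$ is nonzero.

The truncation map $q_!P\to Q[-b]$ is adjoint to a nonzero map $P\to q^*Q[b]$, which is injective since $P$ is simple. As $q$ is smooth with connected fibres, the essential image of $q^*[b]$ is closed under subobjects (\cite[\S4.2.6]{BBD}). So $P$ is degenerate.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}\label{pf12}
Since $H^i(G,K_\chi)$ is dual to $H^{-i}_c(G,(\mathbb{D}K)_{\chi^{-1}})$, it suffices to treat cohomology with compact support. We use induction on $\dim G$, the case $G=0$ being trivial. The use of convolution powers below follows \cite{KW}, and the passage from generic vanishing to all jump loci follows \cite{Sch}.

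\begin{proof}[Proof of Theorem \ref{main2}(i)]
Let $K$ be the convolution of $n=\dim G+1$ copies of $P$. By Corollary \ref{generic}, the constituents of $\pH^iK$ for $i\neq0$ have Euler characteristic zero. By Proposition \ref{degenerate}, each of them either is degenerate or has no cohomology after any twist. So for $\chi$ outside a finite union of proper linear subsets,
\[
R\Gamma_c(G,P_\chi)^{\otimes n}\cong R\Gamma_c(G,K_\chi)\cong R\Gamma_c(G,(\pH^0K)_\chi).
\]
The right side lies in degrees $[-\dim G,\dim G]$. Since $n>\dim G$, the complex $R\Gamma_c(G,P_\chi)$ lies in degree $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{main2}(i) to the perverse cohomology sheaves of $K$. Using Proposition \ref{deligne}, we find a finite union $\Sigma$ of proper linear subsets such that
\[
\dim H^i_c(G,K_\chi)=\eu(\pH^iK)\qquad\text{for }\chi\notin\Sigma.
\]
For each $\chi_0\in\hG$, the characters $\chi$ of $T_\ell G$ with $\chi_0\chi\notin\Sigma$ are Zariski dense in $\Spec R$. So if $j\leq\eu(\pH^iK)$, semicontinuity gives $V^i_j(K)=\hG$.

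Otherwise $V^i_j(K)\subset\Sigma$. Let $\chi_0\widehat{G/B}$ be one of the linear subsets making up $\Sigma$, and let $q:G\to G/B$. By the projection formula,
\[
V^i_j(K)\cap\chi_0\widehat{G/B}=\chi_0\cdot V^i_j(q_!K_{\chi_0}).
\]
By induction, this is a finite union of linear subsets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(ii)]
Choose $\chi_0\in\hG_{B,\psi}$. Then $V^i_1(q_!P_{\chi_0})$ is all of $\widehat{G/B}$. By part (i) for $G/B$, this forces $\pH^i(q_!P_{\chi_0})\neq0$. Now use (\ref{range}).
\end{proof}

\subsection{Proof of Theorem \ref{main3}}\label{pf3}
Part (ii) follows from part (i), Corollary \ref{generic} and Propositions \ref{deligne} and \ref{degenerate}. For part (i) we begin with finite coefficients.

\begin{lem}\label{finite}
Let $K$ be a nonzero constructible complex of $\F$-sheaves on an abelian variety $A$. Then $R\Gamma(A,K_\chi)\neq0$ for some character $\chi$ of finite order with values in $\overline{\F}^\times$.
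\end{lem}

\begin{proof}
Suppose not. Spread out $A$ and $K$ over a finitely generated subring of $k$ containing $1/\ell$. After localizing, $K$ is universally locally acyclic (\cite[Th.~finitude, 2.13]{SGA}) and nonzero on each fibre. Rank one local systems on a geometric closed fibre extend over the strict henselization of the base, and the twisted cohomology groups of the two fibres agree. So we may assume that $k$ is the algebraic closure of a finite field.

By Nakayama's lemma, $\M(K_\chi)=0$ for all $\chi$ of finite order. Lemma \ref{exact}(ii), applied over $\F((t))$, shows that the same holds for the constituents of $K$. Enlarging $\F$, we may thus assume that $K$ is an absolutely simple perverse sheaf. Both $A$ and $K$ descend to a finite field.

Let $k_1$ be any finite extension of that field. The Lang torsor defines a local system $\cL$ of rank one over the group ring $\F[A(k_1)]$. Geometrically, and after extending scalars to $\overline\F$, it is an iterated extension of sheaves $\cL_\chi$. So $R\Gamma(A,K\otimes\cL)=0$. The trace formula over this finite ring (\cite[Rapport, 4.10]{SGA}) gives
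\[
\sum_{x\in A(k_1)}\operatorname{Tr}(\mathrm{Fr}_x,K_x)\,[x]=0.
\]
Hence all Frobenius traces of $K$ vanish. But on a dense open subset of its support, $K$ is a shift of an absolutely irreducible local system with finite monodromy. The character of this representation is not identically zero, by Burnside's theorem. This contradicts Chebotarev's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(i)]
First let $G=A$ be an abelian variety. By Lemma \ref{exact}(ii) we may assume that $K$ is perverse. Let $K_\cO$ be an $\cO$-model with perverse reduction $\overline K$. By Lemma \ref{finite}, after a twist we have $\M(\overline K)\neq0$. Let $\xi$ be a minimal prime in its support. By Proposition \ref{ampab} and Lemma \ref{acyc}, $\M(\overline K)_\xi$ has cohomology in exactly one degree. If $\M(K)$ were zero, the cohomology of $\M(K_\cO)_\xi$ would be nonzero and killed by a power of $\varpi$. Its reduction would then have cohomology in at least two degrees. Hence $\M(K)\neq0$, and one of its closed fibres is nonzero.

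Next let $G=\mathbb{G}_m$, and suppose that no twist of $K\neq0$ has cohomology with compact support. By Corollary \ref{generic}, the constituents of $K$ have Euler characteristic zero. By the Grothendieck--Ogg--Shafarevich formula they are lisse and tame, so they have the form $\cL_\chi[1]$. After a twist, the top cohomology sheaf of $K$ has a constant quotient. Its $H^2_c$ is then nonzero and survives in $R\Gamma_c(G,K)$, a contradiction.

In the remaining cases, choose a one-dimensional subtorus $T$ and let $q:G\to G/T$. If no twist of $K$ has cohomology with compact support, then $q_!K_\chi=0$ for all $\chi$, by induction on the dimension. Every character of $\Pi(T)$ extends to $\Pi(G)$. So by base change and the previous paragraph, $K$ vanishes on every fibre of $q$.
\end{proof}

\section{Consequences for cohomology in characteristic $\ell$}\label{conseq}

\begin{proof}[Proof of Corollary \ref{cor1}]
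The complex $\cF[\dim\operatorname{Supp}\cF]$ lies in perverse degrees $\leq0$. So it suffices to show that $\varinjlim_nH^i(A,[\ell^n]^*P)=0$ for $P$ perverse and $i>0$. The dual of this space is $H^{-i}\M(\mathbb{D}P)$. Suppose that $\M(\mathbb{D}P)$ has cohomology in negative degrees, and let $\xi$ be minimal in the union of the supports of these modules. By Proposition \ref{ampab}, $\M(\mathbb{D}P)_\xi$ is represented by a free complex in degrees $\geq-\frac12\hgt\xi$. Applying Lemma \ref{acyc} to its terms of degree $\leq0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The locus is Zariski closed and defined over $\F_\ell$, so we may take $\Omega=\overline\F_\ell$. All characters then have finite order. The Albanese map $f:X\to G$ to a semiabelian variety identifies $H_1(G,\Z)$ with $H_1(X,\Z)$ modulo torsion. So each of the finitely many components of the character variety has the form $\rho_0\cdot\Hom(H_1(G,\Z),\Omega^\times)$, with $\rho_0$ valued in a finite field $\F$.

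Let $K=f_*\cL_{\rho_0}\otimes\F((t))$. By the comparison of \'etale and singular cohomology, the locus in this component is $\rho_0$ times the set of $\chi\in\hG$ of finite order with $\dim H^i(G,K_\chi)\geq j$. The characters of finite order in a linear subset $\hG_{B,\psi}$ form either the empty set or a torsion translate of the subtorus $\Hom(H_1(G/B,\Z),\Omega^\times)$. We conclude by Theorem \ref{main1}.
\end{proof}

\appendix
\section{Appendix: Isogeny towers and toric boundaries}

\subsection{Betti numbers in isogeny towers}
We bound Betti numbers by Euler characteristics of linear sections and compute these with characteristic cycles, as in \cite{QST}. The use of the trivial cotangent bundle in this context goes back to \cite{FK}.

We use the theory of \cite{Sa}. A constructible complex $K$ of $\F$-sheaves on a smooth variety $X$ has a singular support $SS(K)$ and a characteristic cycle $CC(K)$ in $T^*X$. They are conical of dimension $\dim X$ and commute with \'etale pullback. Let $\iota:Y\to X$ be a smooth closed subvariety of codimension $j$ which is properly transversal to $SS(K)$. Then $\iota^!K\cong\iota^*K[-2j]$. If $X$ is projective, the pullback and index formulas (\cite[Thms.~7.6, 7.13]{Sa}; compare \cite[\S2]{QST}) give
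\begin{equation}\label{index}
\eu(K|_Y)=\pm\deg\big(\overline{CC(K)}\cdot\overline{T^*_YX}\big),
\end{equation}
where the closures are taken in the projective completion of $T^*X$.

A general hyperplane section is properly transversal. Indeed, the projectivization of $SS(K)$ has dimension less than $\dim X$, and being conormal to one of its points imposes $\dim X$ conditions on a hyperplane. Moreover, a general hyperplane contains the base of no component of $SS(K)$.

\begin{prop}\label{growth}
Let $P$ be a perverse $\F$-sheaf on an abelian variety $A$ of dimension $g$. As $n$ runs over the positive integers invertible in $k$,
\[
\dim H^i(A,[n]^*P)=O(n^{2g-2|i|}).
\]
\end{prop}

\begin{proof}
Fix a projective embedding of $A$. For each $n$ choose successive general hyperplane sections $A=Y_0\supset Y_1\supset\cdots\supset Y_g$, and put $P_j=([n]^*P)|_{Y_j}[-j]$. By transversality, $P_j$ is perverse.

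We first show that $\eu(P_j)=O(n^{2g-2j})$. The projective completion of $T^*A$ is $A\times\mathbb{P}^g$. Let $\zeta$ be the hyperplane class of $\mathbb{P}^g$, and write
\[
\overline{CC(P)}=\sum_mu_m\,\zeta^{g-m},\qquad\overline{T^*_{Y_j}A}=\sum_mv_m\,\zeta^m,
\]
where $u_m$ has codimension $m$ and $v_m$ has dimension $m$ in $A$. The class $v_m$ is supported on $Y_j$, so it vanishes for $m>g-j$. Its numerical class does not depend on the choice of the smooth linear section $Y_j$.

The differential of $[n]$ is a nonzero scalar and $CC(P)$ is conical. So $\overline{CC([n]^*P)}$ is the pullback of $\overline{CC(P)}$ under $[n]\times\mathrm{id}$. Since $[n]^*$ acts on $H^{2m}(A,\Q_\ell)$ by $n^{2m}$, formula (\ref{index}) gives
\[
\eu(P_j)=\pm\sum_{m\leq g-j}n^{2m}\deg(u_m\cdot v_m)=O(n^{2g-2j}).
\]

Now put $b^i_j=\dim H^i(Y_j,P_j)$, with $b^i_j=0$ for $j>g$. The variety $Y_j\setminus Y_{j+1}$ is affine. So Artin's theorem gives $b^i_j\leq b^{i+1}_{j+1}$ for $i<0$ and $b^i_j\leq b^{i-1}_{j+1}$ for $i>0$. Hence $b^i_j\leq b^0_{j+|i|}$, and
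\[
b^0_j\leq|\eu(P_j)|+2\sum_{j'>j}b^0_{j'}.
\]
By descending induction on $j$ we get $b^0_j=O(n^{2g-2j})$. The proposition follows, since $b^i_0\leq b^0_{|i|}$.
\end{proof}

\subsection{Vanishing along the toric boundary}
The following argument is that of \cite{GL}, where resolution of singularities is assumed. Alterations were used for the same purpose in \cite{FFK}. We give the proof because we need it for all our coefficient fields.

\begin{prop}\label{boundary}
Let $K\in\D(G,E)$. There is a finite product $\Delta\in R$ of nonzero elements of rings $R(T)$, for various one-dimensional subtori $T\subset G$, such that $\alpha_!K_\chi\to\alpha_*K_\chi$ is an isomorphism for every character $\chi$ of $T_\ell G$ with $\chi(\Delta)\neq0$.
\end{prop}

\begin{proof}
Identify the maximal torus of $G$ with $\mathbb{G}_m^s$, and let $\jmath:G\to\overline G$ be the embedding in the associated $(\mathbb{P}^1)^s$-bundle over $A$. It suffices to find $\Delta$ such that $\jmath_*K_\chi$ vanishes on the divisor $\partial=\overline G\setminus G$ whenever $\chi(\Delta)\neq0$. The complexes $K$ for which such a $\Delta$ exists form a thick subcategory.

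Let $\cF_0$ be a local system on a smooth irreducible locally closed subset $X_0\subset G$. Its monodromy becomes a pro-$\ell$ group on a finite \'etale cover of degree prime to $\ell$. We apply Gabber's theorem on alterations of degree prime to $\ell$ (\cite[Thm.~2.1]{IT}) to a compactification of this cover. We obtain a smooth proper variety $\overline U$, a map $\overline f:\overline U\to\overline G$ and an open set $U\subset\overline U$ such that:
\begin{itemize}
\item the complement of $U$ is a strict normal crossings divisor;
\item $f=\overline f|_U$ maps $U$ to $X_0$ and is generically finite of degree prime to $\ell$;
\item $\cF=f^*\cF_0$ has pro-$\ell$ monodromy.
\end{itemize}
Generically on $X_0$, the sheaf $\cF_0$ is a direct summand of $f_*\cF$. By induction on the dimension of the support, we may therefore assume that $K$ is the direct image of $\cF$ on $G$.

Let $\jmath':U\to\overline U$ be the inclusion. By proper base change, we must show that $\jmath'_*(\cF\otimes f^*\cL_\chi)$ vanishes on $\overline f^{-1}(\partial)$. This set is a union of components $D$ of $\overline U\setminus U$. The orders along $D$ of the torus coordinates, in a local trivialization of $G\to A$, define a nonzero cocharacter of $\mathbb{G}_m^s$. Let $T_D$ be its image. A generator $\sigma_D$ of the pro-$\ell$ inertia group of $D$ then maps to a nontrivial element $\gamma_D\in T_\ell T_D$.

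The stalk at a point of $D$ is the cohomology of a commutative group containing $\sigma_D$, with coefficients in $\cF\otimes\chi$. It vanishes if $\sigma_D$ acts without the eigenvalue $1$. So we may take
\[
\Delta=\prod_D\det\big(1-\gamma_D\,\sigma_D\mid\cF\big).\qedhere
\]
\end{proof}

\end{document}
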